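\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Light vertical quasi-isometries]{Light vertical quasi-isometries and quasiregular extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
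We show that the non-constant branched quasisymmetries from a compact bounded turning space into an arbitrary compact metric space correspond bijectively, modulo bounded distance, to the coarsely light vertical quasi-isometries between hyperbolic fillings. This sharpens the extension and trace theorems of Lindquist and Pankka to an equivalence. For arbitrary compact domains, we identify the traces of light vertical quasi-isometries and, for doubling targets, of those of finite multiplicity. We also prove that every quasiregular map of $\R^2$, and in particular every entire function, extends to a quasiregular map of $\R^3$, quantitatively. This solves the three-dimensional case of an extension problem of V\"ais\"al\"a.
\end{abstract}

\maketitle

\section{Introduction}

Quasi-isometries between hyperbolic fillings correspond to power quasisymmetries between the underlying spaces; see Bonk and Schramm \cite{BS} and, for sharp exponents, Huang, Wang, Wang, and Xu \cite{HWWX}. In this article we find the exact form of this correspondence for branched maps. We also solve, in dimension three, the quasiregular extension problem which led Lindquist and Pankka \cite{LP} to look for such a correspondence.

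Let $X$ and $Y$ be compact metric spaces, normalized to have diameter one. A \emph{continuum} is a compact connected set with more than one point. The space $X$ has \emph{$\lambda$-bounded turning} if any two distinct points $x,x'$ lie in a continuum of diameter at most $\lambda d(x,x')$. A continuous map $f\colon X\to Y$ is a \emph{branched quasisymmetry} if there is a homeomorphism $\eta\colon[0,\infty)\to[0,\infty)$ for which
\begin{equation}\label{BQS}\tag{BQS}
\diam fE'\le \eta\left(\frac{\diam E'}{\diam E}\right)\diam fE
\end{equation}
whenever the continua $E$ and $E'$ meet. This notion is due to Guo and Williams \cite{GW}; as in \cite{LP}, the map need not be discrete or open. A homeomorphism $h$ is a \emph{quasisymmetry} if
\[
\frac{d(h(x),h(x'))}{d(h(x),h(x''))}\le\eta\left(\frac{d(x,x')}{d(x,x'')}\right)
\]
for all distinct $x,x',x''$. In both cases the word \emph{power} means that we may take $\eta(t)=C\max\{t^a,t^b\}$ with $a,b>0$.

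The hyperbolic fillings $\widehat X$ and $\widehat Y$ are rooted Gromov hyperbolic graphs with boundaries $X$ and $Y$; see Section \ref{sec:fillings}. A \emph{vertical geodesic} is a geodesic ray issuing from the root. A root-preserving map $\varphi\colon\widehat X\to\widehat Y$ is a \emph{vertical quasi-isometry} if there are $\alpha\ge1$ and $\beta\ge0$ such that
\begin{equation}\label{VQI}\tag{VQI}
\alpha^{-1}|j-k|-\beta\le|\varphi(\gamma(j))-\varphi(\gamma(k))|\le\alpha|j-k|+\beta
\end{equation}
for all vertical geodesics $\gamma$ and all $j,k\in\N_0$. Such a map induces a boundary map $X\to Y$, called its \emph{trace}. The main results of Lindquist and Pankka read as follows.

\begin{thm}[{\cite[Theorems 1.3 and 1.5]{LP}}]\label{thm:LP}
If $X$ has bounded turning, then each branched quasisymmetry $X\to Y$ is the trace of a vertical quasi-isometry. If $Y$ is doubling, then the trace of a vertical quasi-isometry of finite multiplicity is a power branched quasisymmetry of finite multiplicity.
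\end{thm}

These two statements are not converse to each other. The conclusion of the first holds for every H\"older map, by a theorem of Dydak and Virk \cite{DV}. The hypothesis of the second is verified in \cite[Section 12.1]{LP} for extensions of discrete and open maps of finite multiplicity between doubling bounded turning spaces. In general, however, it is too strong: there is an injective branched quasisymmetry of an interval into the plane which has no extension of finite multiplicity (Example \ref{ex:zigzag}).

\subsection{Branched quasisymmetries and light vertical quasi-isometries}

The right condition is coarse lightness, in the sense of Dydak and Weighill \cite{DW}. In our setting it takes the following form.

\begin{defn}
A vertical quasi-isometry $\varphi\colon\widehat X\to\widehat Y$ is \emph{light} if for each $R>0$ there is $D>0$ such that every path in $\widehat X$, whose image has diameter at most $R$, has diameter at most $D$.
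\end{defn}

If $Y$ is doubling, then $\widehat Y$ has bounded degree, and finite multiplicity implies lightness. Thus our first theorem strengthens both halves of the correspondence between branched quasisymmetries and vertical quasi-isometries in Theorem \ref{thm:LP}.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be compact metric spaces.
\begin{enumerate}
\item The trace of a light vertical quasi-isometry $\widehat X\to\widehat Y$ is a power branched quasisymmetry, which is non-constant on each continuum.
\item If $X$ has bounded turning, then each non-constant branched quasisymmetry $X\to Y$ is the trace of a light vertical quasi-isometry, and the latter is unique up to bounded distance.
\item If $X$ is a locally connected continuum, and each non-constant branched quasisymmetry from $X$ into a compact metric space is the trace of a light vertical quasi-isometry, then $X$ has bounded turning.
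\end{enumerate}
\end{thm}

So, for $X$ of bounded turning, the trace is a bijection from the bounded distance classes of light vertical quasi-isometries onto the non-constant branched quasisymmetries. No doubling, discreteness, openness, or multiplicity is assumed, and by (3) bounded turning cannot be weakened. The light extension in (2) may be taken to be the hyperbolic filling of $f$ defined in \cite{LP}.

\subsection{Traces between arbitrary compact spaces}

We deduce Theorem \ref{thm:main} from a description of the traces which needs no hypothesis on $X$. A \emph{$\delta$-chain} is a finite sequence in which consecutive points are at distance at most $\delta$. A Lipschitz map $g$ is \emph{Lipschitz light}, in the sense of Cheeger and Kleiner \cite{CK}, if there is $C\ge1$ such that, for all $\delta>0$, each $\delta$-chain whose image has diameter at most $\delta$ has diameter at most $C\delta$. It is \emph{regular}, in the sense of David and Semmes \cite{DS}, if there is $C\ge1$ such that the preimage of each ball of radius $\delta$ can be covered by $C$ balls of radius $C\delta$. Regular maps are Lipschitz light.

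\begin{thm}\label{thm:traces}
Let $f\colon X\to Y$ be a map between compact metric spaces.
\begin{enumerate}
\item The map $f$ is the trace of a light vertical quasi-isometry if and only if $f=g\circ h$, where $h\colon X\to Z$ is a power quasisymmetry onto a metric space and $g\colon Z\to Y$ is Lipschitz light.
\item If $Y$ is doubling, then $f$ is the trace of a vertical quasi-isometry of finite multiplicity if and only if it has such a factorization with $g$ regular.
\end{enumerate}
\end{thm}

Part (2) determines exactly the class of maps to which the second half of Theorem \ref{thm:LP} applies. Theorems \ref{thm:main} and \ref{thm:traces} are quantitative; in Theorem \ref{thm:main}(2) the constants depend also on a lower bound for $\diam fX$. That branched quasisymmetries of bounded turning spaces factor as in (1) is known: the factorization is the pullback factorization of Guo and Williams \cite{GW}, and its relation to Lipschitz lightness was observed by G.~C.~David \cite{David}. The new point is the equivalence with a condition on the fillings.

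\subsection{Quasiregular extension from the plane to space}

A continuous map $F\in W^{1,n}_{\mathrm{loc}}(\R^n,\R^n)$ is \emph{$K$-quasiregular} if
\begin{equation}\label{QR}\tag{QR}
\norm{DF}^n\le KJ_F
\end{equation}
almost everywhere. If the value $\infty$ is allowed, the map is called \emph{quasimeromorphic}. V\"ais\"al\"a \cite{Vaisala} asked whether every quasiregular map of $\R^{n-1}$ extends to a quasiregular map of $\R^n$. This question is the stated motivation for Theorem \ref{thm:LP}; see \cite[Remark 1.4]{LP}. For homeomorphisms the answer is positive, by Ahlfors \cite{Ahlfors} for $n=3$ and by Tukia and V\"ais\"al\"a \cite{TV} in general. For non-injective maps we are aware only of special cases; see Rickman \cite{Rickman} and Mayer \cite{Mayer}, and also the related constructions in \cite{DP,MM,PW}. We settle the case $n=3$.

\begin{thm}\label{thm:Vaisala}
For each $K\ge1$ there is $K'\ge1$ such that every $K$-quasiregular map $f\colon\R^2\to\R^2$ is the restriction of a $K'$-quasiregular map $F\colon\R^3\to\R^3$. More generally, every non-constant $K$-quasimeromorphic map of $\R^2$ extends to a $K'$-quasimeromorphic map of $\R^3$ having the same poles.
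\end{thm}

In particular, all entire functions extend with one absolute bound for the distortion. The difficulty is that an entire function has no uniform scale: its critical points may be arbitrarily dense and of arbitrarily high order. We let $F$ oscillate, above each point of the plane, on a scale on which $f$ is almost affine, and we let this scale decrease with the height.

Three ideas in the proof come from earlier work. Near critical points we use Mayer's power maps \cite{Mayer}. The method of forcing fast growth by raising the degree in consecutive layers is that of Drasin and Sastry \cite{DSa}. A periodic transition from the identity to an oscillating map was constructed by Nicks and Sixsmith \cite{NS}; we need such a transition over an arbitrary triangulated surface.

Our extension does not preserve the half-spaces, so it does not address the variant of the problem for self-maps of a ball. We also leave V\"ais\"al\"a's question open for $n\ge4$, where the branch set of $f$ has no normal form.

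\subsection{Structure of the article}

The two parts are independent. Part \ref{part:coarse} contains the proofs of Theorems \ref{thm:main} and \ref{thm:traces}. In Part \ref{part:qr} we prove an extension theorem for piecewise smooth surfaces (Proposition \ref{prop:surface}) and deduce Theorem \ref{thm:Vaisala} from it.

\section*{Notation}

We write $d$ for distances in compact spaces and $|v-w|$ for distances in fillings. The relation $A\lesssim B$ means that $A\le CB$ with $C$ depending only on the data, and $A\simeq B$ means that $A\lesssim B\lesssim A$. The word ``bounded'' is used in the same quantitative sense. The multiplicity of a map is the supremum of the cardinalities of its fibers.

\part{Light vertical quasi-isometries}\label{part:coarse}

\section{Hyperbolic fillings and scale functions}\label{sec:fillings}

Let $Z$ be a compact metric space of diameter one, and let $s>1$. Choose a one-point set $P_0\subset Z$ and maximal $s^{-n}$-separated sets $P_n\subset Z$ for $n\ge1$. The vertices of the \emph{hyperbolic filling} $\widehat Z$ are the pairs $v=(c_v,\ell(v))$ with $c_v\in P_{\ell(v)}$. We call $\ell(v)$ the \emph{level} of $v$, and put $r_v=s^{-\ell(v)}$ and $B_v=B(c_v,2r_v)$. Two vertices are adjacent if their balls meet and their levels differ by at most one. The root $\ast$ is the vertex of level zero, and $\ell(v)=|v-\ast|$. Different spaces may be filled with different parameters $s$.

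For $z\in Z$ and $0<r\le1$, we fix a vertex $[z,r]$ of level $\lfloor\log_s(1/r)\rfloor$ whose center is closest to $z$, the choice depending only on $z$ and the level. Then $v=[c_v,r_v]$ for each vertex $v$, and $\gamma_z(n)=[z,s^{-n}]$ is a vertical geodesic. A sequence of vertices \emph{tends to $z$} if its levels tend to infinity and its centers converge to $z$. Each vertical geodesic $\gamma$ tends to a point $z$, and $d(z,c_{\gamma(n)})\lesssim s^{-n}$. A map $f$ is the trace of $\varphi$ if $\varphi\circ\gamma$ tends to $f(x)$ whenever the vertical geodesic $\gamma$ tends to $x$.

We begin with the standard distance formula.

\begin{lemma}\label{lemma:distance}
For $v,w\in\widehat Z$,
\[
s^{|v-w|/2}\simeq\frac{d(c_v,c_w)+r_v+r_w}{\sqrt{r_vr_w}}.
\]
In particular, $|[z,r]-[z',r']|\lesssim1$ if and only if $r\simeq r'$ and $d(z,z')\lesssim r$.
\end{lemma}

\begin{proof}
Let $\delta$ be the numerator, and let $m\le\min\{\ell(v),\ell(w)\}$ be the largest level with $s^{-m}\ge d(c_v,c_w)$. Then $s^{-m}\simeq\delta$, and the vertices $\gamma_{c_v}(m)$ and $\gamma_{c_w}(m)$ are equal or adjacent. Hence $|v-w|\le\ell(v)+\ell(w)-2m+1$. Conversely, if $v=u_0,\dots,u_N=w$ is a geodesic, then
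\[
\delta\lesssim\sum_i r_{u_i}\le\sum_i\min\{s^ir_v,s^{N-i}r_w\}\lesssim s^{N/2}\sqrt{r_vr_w}.\qedhere
\]
\end{proof}

By this lemma, $\widehat Z$ is Gromov hyperbolic and roughly similar to the hyperbolic cone of Bonk and Schramm over $Z$. We use two classical results. The first is geodesic stability \cite[Theorem 1.3.2]{BuS}: a finite quasigeodesic stays within bounded distance of any geodesic with the same endpoints. The second is the Bonk--Schramm extension theorem \cite[Theorem 7.4]{BS}: each power quasisymmetry $X\to Z$ is the trace of a quasi-isometry $\widehat X\to\widehat Z$, which we may assume to preserve the root.

Up to bounded distance, a vertical quasi-isometry is determined by its trace and one function.

\begin{defn}
A function $\omega\colon X\times(0,1]\to(0,1]$ is a \emph{scale function} for $f\colon X\to Y$ if there are $0<a\le b$ for which the following conditions hold.
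\begin{itemize}
\item[(S1)] $\omega(x,1)\simeq1$, and $(r/R)^b\lesssim\omega(x,r)/\omega(x,R)\lesssim(r/R)^a$ for $r\le R$.
\item[(S2)] If $d(x,x')\le r$, then $\omega(x',r)\simeq\omega(x,r)$ and $d(f(x),f(x'))\lesssim\omega(x,r)$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lemma:scale}
A vertical quasi-isometry $\varphi\colon\widehat X\to\widehat Y$ is Lipschitz and has a trace $f$. The function $\omega(x,r)=r_{\varphi([x,r])}$ is a scale function for $f$, and
\begin{equation}\label{eq:form}
\bigl|\varphi([x,r])-[f(x),\omega(x,r)]\bigr|\lesssim1
\end{equation}
for all $x$ and $r$. Conversely, if $\omega$ is a scale function for a map $f$, then each root-preserving map $\varphi$ satisfying \eqref{eq:form} is a vertical quasi-isometry with trace $f$, and such maps exist.
\end{lemma}

\begin{proof}
Adjacent vertices on different levels lie on a common vertical geodesic, and adjacent vertices on the same level have a common neighbor on the previous level. So $\varphi$ is $2(\alpha+\beta)$-Lipschitz, as observed in \cite{LP}.

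Let $x\in X$ and $w_n=\varphi(\gamma_x(n))$. For $j\le k$, geodesic stability places $w_j$ within a bounded distance $H$ of a geodesic from $\ast$ to $w_k$. Thus
\[
\alpha^{-1}(k-j)-\beta-2H\le\ell(w_k)-\ell(w_j)\le\alpha(k-j)+\beta,
\]
which is (S1). By Lemma \ref{lemma:distance}, $d(c_{w_n},c_{w_{n+1}})\lesssim r_{w_n}$. Hence the centers converge to a point $f(x)$ with $d(f(x),c_{w_n})\lesssim r_{w_n}$, and \eqref{eq:form} follows. Every vertical geodesic tending to $x$ stays within bounded distance of $\gamma_x$, so $f$ is the trace of $\varphi$. If $d(x,x')\le r$, then $[x,r]$ and $[x',r]$ are at bounded distance, and so are their images. Now \eqref{eq:form} and Lemma \ref{lemma:distance} give (S2).

For the converse, the map given by $\varphi(\ast)=\ast$ and $\varphi(v)=[f(c_v),\omega(c_v,r_v)]$ for $v\ne\ast$ satisfies \eqref{eq:form}, by (S1), (S2), and Lemma \ref{lemma:distance}. Let $\varphi$ be any root-preserving map satisfying \eqref{eq:form}, and let $\gamma$ be a vertical geodesic tending to $x$. For the same reasons, $\varphi(\gamma(n))$ is within bounded distance of $[f(x),\omega(x,s^{-n})]$. These vertices lie on $\gamma_{f(x)}$, and by (S1) they form a quasigeodesic tending to $f(x)$.
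\end{proof}

\begin{remark}
A map with a scale function is H\"older, and an $a$-H\"older map has the scale function $r^a$. So Lemma \ref{lemma:scale} recovers, for fillings, the theorem of Dydak and Virk quoted in the introduction.
\end{remark}

\section{Traces of light vertical quasi-isometries}

The main step is to show that lightness turns the scale function into a metric.

\begin{lemma}\label{lemma:metric}
Let $\varphi$ be a light vertical quasi-isometry with trace $f$ and scale function $\omega$. Then there is a metric $\rho$ on $X$ satisfying
\begin{equation}\label{eq:rho}
\rho(x,x')\simeq\omega(x,d(x,x'))\qquad\text{for }x\ne x'.
\end{equation}
The identity $(X,d)\to(X,\rho)$ is a power quasisymmetry, and $f\colon(X,\rho)\to Y$ is Lipschitz light. If $Y$ is doubling and $\varphi$ has finite multiplicity, then $f\colon(X,\rho)\to Y$ is regular.
\end{lemma}

\begin{proof}
Put $q(x,x)=0$ and $q(x,x')=\omega(x,d(x,x'))+\omega(x',d(x,x'))$ for $x\ne x'$. By (S2), the two summands are comparable and $d(f(x),f(x'))\lesssim q(x,x')$.

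Let $0<\delta\le1$. By (S1), for each $x$ there is $r_x\in(0,1]$ with $\omega(x,r_x)\simeq\delta$. The vertices $v_x=[x,r_x]$ have two properties:
\begin{itemize}
\item[(a)] $|\varphi(v_x)-[f(x),\delta]|\lesssim1$;
\item[(b)] $|v_x-v_{x'}|\lesssim1$ if and only if $q(x,x')\lesssim\delta$.
\end{itemize}
Indeed, (a) follows from \eqref{eq:form}. For (b), note that by (S1) the condition $q(x,x')\lesssim\delta$ is equivalent to $d(x,x')\lesssim r_x$. When it holds, (S1) and (S2) give $\omega(x',r_x)\simeq\delta$, and hence $r_{x'}\simeq r_x$. So (b) follows from Lemma \ref{lemma:distance}.

We claim that, for all $\delta>0$ and all points $x_0,\dots,x_m$,
\begin{equation}\label{eq:chain}
\max_i q(x_{i-1},x_i)\le\delta\ \text{ and }\ \diam\{f(x_i)\}_i\le\delta\quad\Longrightarrow\quad q(x_0,x_m)\lesssim\delta.
\end{equation}
Since $q\le2$, we may assume that $\delta\le1$. By (b), consecutive vertices $v_{x_i}$ are joined by paths of bounded length. By (a) and the Lipschitz property, $\varphi$ maps the concatenation of these paths into a bounded neighborhood of $[f(x_0),\delta]$. Lightness yields $|v_{x_0}-v_{x_m}|\lesssim1$, and (b) proves the claim.

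Let $\rho(x,x')$ be the infimum of the sums $\sum_iq(x_{i-1},x_i)$ over all finite sequences from $x$ to $x'$. A sequence with sum $\delta$ satisfies the hypothesis of \eqref{eq:chain} with a bounded multiple of $\delta$ in place of $\delta$. Hence $q\lesssim\rho\le q$, and $\rho$ is a metric satisfying \eqref{eq:rho}. The identity is a power quasisymmetry by (S1), and $f$ is Lipschitz light by \eqref{eq:chain}.

Finally, suppose that $\widehat Y$ has bounded degree and $\varphi$ has finite multiplicity. Let $y\in Y$ and $\delta\le1$. By (a), the vertices $v_x$ for $x\in f^{-1}B(y,\delta)$ are mapped into a bounded neighborhood of $[y,\delta]$, so their number is bounded. By (b), the points giving the same vertex form a set of $\rho$-diameter $\lesssim\delta$. Thus $f$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
Both conditions are necessary by Lemma \ref{lemma:metric}. For sufficiency, let $f=g\circ h$ with $g$ Lipschitz light. We may assume that $\diam Z=1$, and we fill $Z$ with the same parameter as $Y$. Let $\theta\colon\widehat X\to\widehat Z$ be a root-preserving quasi-isometry with trace $h$, and let $\omega$ be its scale function. Define
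\[
\psi\colon\widehat Z\to\widehat Y,\quad\psi(u)=[g(c_u),r_u],\qquad\text{and}\qquad\varphi=\psi\circ\theta.
\]
Since $g$ is Lipschitz, $\omega$ is also a scale function for $f$, and $\varphi$ satisfies \eqref{eq:form}. So $\varphi$ is a vertical quasi-isometry with trace $f$.

Consider a path in $\widehat X$ whose image under $\varphi$ has diameter at most $R$, and let $u_0,\dots,u_m$ be its image under $\theta$. In this paragraph constants depend on $R$. Since $\psi$ preserves levels, all radii $r_{u_i}$ are comparable to one number $\delta$. By Lemma \ref{lemma:distance}, the centers $c_{u_i}$ form a $C\delta$-chain whose image under $g$ has diameter at most $C\delta$. So the chain has diameter $\lesssim\delta$, and the set $\{u_i\}$ is bounded. As $\theta$ is a quasi-isometry, the original path is bounded. Thus $\varphi$ is light.

Suppose now that $Y$ is doubling and $g$ is regular. Then $Z$ is doubling: cover the image of a ball of radius $\delta$ by boundedly many balls of radius $\delta/(2C)$, and apply regularity to each of them. Hence $X$ is doubling \cite[Theorem 10.18]{He}, the graph $\widehat X$ has bounded degree, and $\theta$ has finite multiplicity. The centers of the vertices in $\psi^{-1}(w)$ form an $r_w$-separated subset of $g^{-1}B_w$, so their number is bounded. Therefore $\varphi$ has finite multiplicity.
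\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Let $\varphi$, $f$, $\omega$, and $\rho$ be as in Lemma \ref{lemma:metric}, and let $E$ be a continuum. For each $\delta>0$, any two points of $E$ are joined by a $\delta$-chain in $(E,\rho)$. Since $f$ is Lipschitz light on $(X,\rho)$, we have $\diam fE\simeq\diam_\rho E$. By \eqref{eq:rho} and (S1), it follows that
\begin{equation}\label{eq:continuum}
\diam fE\simeq\omega(x,\diam E)\qquad\text{for }x\in E.
\end{equation}
Applying this at a common point of $E$ and $E'$ gives \eqref{BQS} with $\eta(t)=C\max\{t^a,t^b\}$.

(2) Let $X$ have $\lambda$-bounded turning, and let $f$ be a non-constant branched quasisymmetry. Comparison with the continuum $X$ shows that $\diam fE>0$ for each continuum $E$. Following \cite{GW}, for $x\ne x'$ let $\rho(x,x')$ be the infimum of $\diam fE$ over the continua $E$ containing $x$ and $x'$. If $E_{xx'}$ is such a continuum of diameter at most $\lambda d(x,x')$, then \eqref{BQS} yields
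\[
\rho(x,x')\le\diam fE_{xx'}\le\eta(\lambda)\rho(x,x').
\]
So $\rho$ is a metric and
\[
\frac{\rho(x,x')}{\rho(x,x'')}\le\eta(\lambda)\,\eta\left(\lambda\frac{d(x,x')}{d(x,x'')}\right).
\]
Thus the identity $(X,d)\to(X,\rho)$ is a quasisymmetry, and a power quasisymmetry since $X$ is connected \cite[Theorem 11.3]{He}. The map $f$ is $1$-Lipschitz on $(X,\rho)$. A $\delta$-chain in $(X,\rho)$, whose image has diameter at most $\delta$, lies in a continuum whose image has diameter at most $5\delta$. Hence $f$ is Lipschitz light, and Theorem \ref{thm:traces} provides a light extension.

For uniqueness, let $\varphi$ be any light vertical quasi-isometry with trace $f$. Since $X$ is a continuum, the component of $x$ in $\bar B(x,r/2)$ has diameter at least $r/2$ for $r\le1$. By \eqref{eq:continuum} and (S2), we obtain
\begin{equation}\label{eq:unique}
\omega(x,r)\simeq\diam fB(x,r).
\end{equation}
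By \eqref{eq:form}, this determines $\varphi$ up to bounded distance.

(3) Let $d_M(x,x')$ be the infimum of the diameters of the continua containing $x$ and $x'$. By local connectedness, $d_M$ induces the topology of $X$, and each continuum has the same diameter in $d$ and in $d_M$. So the identity $X\to(X,d_M)$ is a branched quasisymmetry. If it is the trace of a light vertical quasi-isometry, then \eqref{eq:continuum}, applied to the components used above, gives $\omega(x,r)\simeq r$. Now (S2) gives $d_M\lesssim d$, which is bounded turning.
\end{proof}

\begin{remark}
The hyperbolic filling of $f$ in \cite[Definition 12.1]{LP} sends $v\ne\ast$ to a vertex $w$ of maximal level with $fB_v\subset B_w$. Then $r_w\simeq\diam fB_v$. By \eqref{eq:unique} and \eqref{eq:form}, this map is within bounded distance of the light extension in Theorem \ref{thm:main}(2), and hence is itself light.
\end{remark}

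\begin{example}\label{ex:zigzag}
Let $S=\{0\}\cup\{2^{-k}\colon k\in\N_0\}$, and let $f$ be the injective Lipschitz map
\[
f(x)=\bigl(\dist(x,S),e^{-1/x}\bigr),\qquad f(0)=0,
\]
from $[0,1]$ into a square. The right half of an interval $I\subset[0,1]$ contains at most three break points of $\dist(\cdot,S)$. So $\diam fI\ge(\diam I)/8$, and $f$ is a branched quasisymmetry.

Suppose that $f$ is the trace of a vertical quasi-isometry of finite multiplicity. By \eqref{eq:unique} we have $\omega(x,r)\simeq r$, and by Lemma \ref{lemma:metric} the map $f$ is regular in the Euclidean metric. But $f^{-1}B(0,2^{-m})$ contains the $2^{-m}$-separated points $2^{-k}$, $\log_2m\le k\le m$, whose number is unbounded. This is a contradiction.
\end{example}

\part{Quasiregular extension from the plane}\label{part:qr}

\section{Tilings and Alexander maps}

We write $\R^3=\C\times\R$ and $\R^3_+=\C\times[0,\infty)$, and let $e_3$ be the vertical unit vector. The sphere $\s^2$ is oriented by its outward normal. For a $3\times2$ matrix $D$ and a vector $\nu$, we write $\det(D,\nu)$ for the determinant of the matrix obtained by adding $\nu$ as the last column.

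Let $m$ be a positive function. We say that a locally Lipschitz map $F$ between oriented $n$-dimensional manifolds \emph{has stretch $m$} if $\norm{DF}\lesssim m$ and $J_F\gtrsim m^n$ almost everywhere. Such a map satisfies \eqref{QR}, and all singular values of $DF$ are comparable to $m$. Consequently, \emph{the property persists if $DF$ is changed by a matrix whose norm is a sufficiently small multiple of $m$.} By the area formula, preimages of null sets under such maps are null, so the chain rule applies to their compositions and stretches multiply.

Let $\cE$ be the tiling of $\C$ by equilateral triangles with vertex set $\Z+\Z e^{i\pi/3}$. A triangle is \emph{upward} if it is a translate of a positive multiple of $[0,1,e^{i\pi/3}]$. Let $\cT_0$ be the barycentric subdivision of $\cE$, and let $\cT_k=2^{-k}\cT_0$. We call the closed triangles of $\cT_k$ \emph{tiles of generation $k$}. The tiling $\cT_0$ is cut out by the lines through lattice points with directions in $(\pi/6)\Z$. Therefore $\cT_{k+1}$ refines $\cT_k$.

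Let $z_0$ be the center of $[0,1,e^{i\pi/3}]$. Fix a diffeomorphism of the tile $[0,1/2,z_0]$ onto the spherical triangle with corresponding vertices $1$, $e^{i\pi/3}$, $e_3$, which has constant speed on $[0,1/2]$. Repeated reflection extends it to an \emph{Alexander map}
\[
\cA\colon\C\to\s^2.
\]
It maps the upward triangles of $\cE$ homeomorphically onto the upper hemisphere and the other triangles onto the lower one. It is a sense-preserving smooth embedding on each tile of $\cT_0$, and it has stretch $1$.

The counterclockwise boundary of an upward lattice triangle of side $d$ consists of $3d$ edges, each of which is a counterclockwise edge of an upward triangle of $\cE$. Hence \emph{$\cA$ winds this boundary $d$ times around the equator, positively and at constant speed.}

\begin{lemma}\label{lemma:Lattes}
There are Lipschitz maps $\Lambda\colon\s^2\to\s^2$ and $P\colon\R^3\to\R^3$ with the following properties. The iterate $\Lambda^k$ has stretch $2^k$, with constants independent of $k$. The map $P$ has stretch $1$, and
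\[
P(y)=y\quad\text{for }|y|\le1,\qquad P(y)=|y|\,\Lambda(y/|y|)\quad\text{for }|y|\ge e.
\]
\end{lemma}

\begin{proof}
The fibers of $\cA$ are the orbits of the group of even products of reflections in the lines of $\cE$. Conjugation by $x\mapsto2x$ maps this group into itself. So $\Lambda(\cA(x))=\cA(2x)$ defines a map $\Lambda$, of Latt\`es type. The identity $\Lambda^k(\cA(x))=\cA(2^kx)$ gives the first claim.

The cone $Q(y)=|y|\Lambda(y/|y|)$ has stretch $1$ and is a local diffeomorphism near some unit vector $y_0$. For small $\delta>0$, both $y\mapsto y_0+\delta y$ and $y\mapsto Q(y_0+\delta y)$ are sense-preserving smooth embeddings of the closed unit ball into $B(0,e)$. By the disc theorem \cite{Palais}, they extend to diffeomorphisms $\phi_1$ and $\phi_2$ of $\R^3$ which are the identity outside $B(0,e)$. We take $P=\phi_2^{-1}\circ Q\circ\phi_1$.
\end{proof}

\section{Extension of piecewise smooth surfaces}

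\begin{defn}
A continuous map $G\colon\C\to\R^3$ is \emph{$L$-admissible} if, for each $x\in\C$, there are $k\in\N_0$ and a unit vector $\nu$ with the following property: on each tile $Q\in\cT_k$ containing $x$, the map $G|_Q$ is $C^1$, and its derivative $D$ at $x$ satisfies
\[
0<\norm{D}^2\le L\det(D,\nu).
\]
\end{defn}

Note that there is no uniform bound for the generation $k$ or for the modulus of continuity of the derivative.

\begin{prop}\label{prop:surface}
Each $L$-admissible map $G$ extends to a locally Lipschitz map $F\colon\R^3_+\to\R^3$ satisfying \eqref{QR} with $K$ depending only on $L$.
\end{prop}

We divide the proof into three lemmas. They involve a small parameter $\varepsilon\in(0,1/2)$. Unless stated otherwise, implicit constants in this section depend only on $L$, and not on $\varepsilon$.

\subsection{Triangulation}

\begin{lemma}\label{lemma:triangulation}
For each sufficiently small $\varepsilon$, there are functions $\sigma,\mu\colon\C\to(0,\infty)$ and a locally finite triangulation $\cK$ of $\C$ with the following properties.
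\begin{enumerate}
\item The function $\sigma\le1/4$ is $\varepsilon$-Lipschitz, $\mu$ is smooth, and $|\nabla\log\mu|\le\varepsilon/\sigma$.
\item The vertices of $\cK$ are colored by $0,1,2$ so that each triangle $\tau$ has all three colors. On $\tau$ we have $\diam\tau\simeq\sigma$ and $\operatorname{area}\tau\simeq\sigma^2$.
\item The piecewise affine map $\widetilde G$, which agrees with $G$ at the vertices, satisfies $\norm{D\widetilde G}\lesssim\mu$ and $\norm{DG-D\widetilde G}\lesssim\varepsilon\mu$ almost everywhere.
\item For each vertex $b$ there is a unit vector $\nu_b$ such that $\det(D\widetilde G,\nu_b)\gtrsim\mu^2$ on every triangle containing $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\C$, and let $k$ and $\nu$ be as in the definition. At most twelve tiles of $\cT_k$ contain $x$. The derivatives at $x$ on two consecutive tiles agree in one direction, and each of them has least singular value at least $1/L$ times its norm. So the norms of all these derivatives are comparable to one number $\mu_x$. Choose an open disc $U_x$ about $x$, contained in the union of these tiles and of smaller diameter than they are, so small that within $U_x$ the derivative on each tile differs from its value at $x$ by at most $\varepsilon\mu_x$. For small $\varepsilon$, we have $\norm{DG}\simeq\mu_x$ almost everywhere in $U_x$. A partition of unity gives a smooth function $\mu$ with $\mu\simeq\mu_x$ in each $U_x$.

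We now choose $\sigma$ so that (1) holds and each disc $\bar B(y,\sigma(y))$ is contained in some $U_x$. These requirements hold for every $\varepsilon$-Lipschitz positive function below a suitable positive continuous function $\sigma_*$, so we may take $\sigma(y)=\inf_z\bigl(\sigma_*(z)+\varepsilon|y-z|\bigr)$.

Consider the maximal tiles $Q$, among all generations, which satisfy $\diam Q\le\min_Q\sigma$. They form a locally finite tiling, and none has generation zero. By maximality, $\diam Q\le\sigma\le3\diam Q$ on $Q$. So the generations of two such tiles which meet differ by at most one. Regard each $Q$ as a polygon whose vertices are all vertices of this tiling on $\partial Q$. Let $\cK$ be the barycentric subdivision of the resulting complex, colored by dimension. Its triangles have only finitely many shapes up to similarity, and (2) follows.

The maximal tiles containing a vertex $b$ lie in $\bar B(b,\sigma(b))$, and hence in some $U_x$. Each of them is then contained in one of the tiles used to define $U_x$. So, on each triangle $\tau$ containing $b$, the derivative $DG$ is within $\varepsilon\mu_x$ of one of the derivatives $D$ at $x$. By (2), we have $\norm{D\widetilde G-D}\lesssim\varepsilon\mu_x$ on $\tau$. This gives (3), and for small $\varepsilon$ also (4) with $\nu_b=\nu$.
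\end{proof}

By (1) and (2), both $\sigma$ and $\mu$ are constant on each triangle up to a bounded factor.

\subsection{The boundary layer}

We next unfold $\widetilde G$, in a thin layer, into a surface which winds around a moving center $\Gamma$.

\begin{lemma}\label{lemma:layer}
There are locally Lipschitz maps $\Gamma,V\colon\C\to\R^3$ satisfying
\begin{equation}\label{eq:V}
\norm{D\Gamma}+\norm{DV}\lesssim\mu,\qquad|V|\simeq\mu\sigma,\qquad\det(DV,V)\gtrsim\mu^3\sigma,
\end{equation}
with the following property. For each $R\ge1$, there is a map $F_1$ on the layer $\{(x,t)\colon0\le t\le\sigma(x)\}$, having stretch $\mu(x)$ with constants depending only on $L$ and $R$, for which
\[
F_1(x,0)=\widetilde G(x)\qquad\text{and}\qquad F_1(x,\sigma(x))=\Gamma(x)+RV(x).
\]
\end{lemma}

\begin{proof}
Let $\tau\in\cK$ have vertices $b_0,b_1,b_2$, indexed by color. Put $p_i=G(b_i)$ and $n_i=\mu(b_i)\sigma(b_i)\nu_{b_i}$. In the prism $\tau\times[0,1]$, we identify $\tau$ with the bottom face and set $m_{ij}=((b_i+b_j)/2,1)$ for $i\le j$. The trapezoid $W=[b_0,b_1,m_{12},m_{02}]$ and the triangle $W'=[b_0,m_{01},m_{02}]$ cut the prism into three convex polyhedra. Coning them from $m_{22}$, $m_{11}$, and $m_{00}$ divides the prism into the five pyramids
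\[
m_{22}*\tau,\qquad m_{22}*W,\qquad m_{11}*W,\qquad m_{11}*W',\qquad m_{00}*W'.
\]
Dividing $W$ along $[b_0,m_{12}]$, we obtain seven tetrahedra. Let $\Psi$ be affine on each of them, with
\[
\Psi(b_i)=p_i,\qquad\Psi(m_{ii})=p_i+(-1)^iRn_i,\qquad\Psi(m_{ij})=p_i+R(p_i-p_j)\quad(i<j).
\]
The subdivision of a lateral face, and the values on it, depend only on the colored edge below it. So $\Psi$ is well defined on $\C\times[0,1]$.

We check that $\Psi$ preserves orientation. In the plane $\Pi$ through $p_0,p_1,p_2$, use affine coordinates in which these points are $(0,0),(1,0),(0,1)$. Then $\Psi$ maps $\tau$, $W$, and $W'$ homeomorphically onto the convex polygons
\begin{gather*}
[(0,0),(1,0),(0,1)],\qquad[(0,0),(1,0),(1+R,-R),(0,-R)],\\
\text{and}\qquad[(0,0),(-R,0),(0,-R)],
\end{gather*}
which lie in three different quadrants. Orient $\Pi$ by $\widetilde G|_\tau$. By Lemma \ref{lemma:triangulation}(4), the apexes $m_{00}$ and $m_{22}$ go to the positive side of $\Pi$ and $m_{11}$ to the negative side, all at distance $\gtrsim\mu\sigma$ from $\Pi$. Two tetrahedra with a common face have either a common base or a common apex. In both cases their images lie on opposite sides of the image of this face. So $\Psi$ has the same orientation on all seven tetrahedra, and it is positive on $m_{22}*\tau$.

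Each image tetrahedron has diameter $\lesssim R\mu\sigma$. Its base has at least the area of $[p_0,p_1,p_2]$, so its volume is $\gtrsim(\mu\sigma)^3$. By Lemma \ref{lemma:triangulation}(1) and (2), the map $F_1(x,t)=\Psi(x,t/\sigma(x))$ therefore has stretch $\mu$.

The top of the prism consists of the four triangles
\[
[m_{00},m_{01},m_{02}],\quad[m_{01},m_{11},m_{02}],\quad[m_{11},m_{12},m_{02}],\quad[m_{02},m_{12},m_{22}].
\]
Each is listed with the orientation of $[b_0,b_1,b_2]$, has a quarter of its area, and contains exactly one vertex $m_{ii}$. On the top we have $\Psi=\Gamma+RV$, where $\Gamma$ and $V$ are affine on these triangles and
\[
\Gamma(m_{ij})=p_i,\qquad V(m_{ii})=(-1)^in_i,\qquad V(m_{ij})=p_i-p_j\quad(i<j).
\]
Thus $\norm{D\Gamma}+\norm{DV}\lesssim\mu$ and $|V|\lesssim\mu\sigma$. In each of the four cases, the determinant of the three vertex values of $V$, in the listed order, is $\det(p_1-p_0,p_2-p_0,n_i)$. Hence
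\[
\det(DV,V)=4\det(D\widetilde G,n_i)\gtrsim\mu^3\sigma.
\]
This also implies that $|V|\gtrsim\mu\sigma$, and the proof is complete.
\end{proof}

\subsection{Filling the half-space}

Radial expansion of $V$ has bounded distortion only up to heights comparable to $\sigma$. To go further, we halve the scale of oscillation along a sequence of almost horizontal surfaces, which move to infinity very slowly.

\begin{lemma}\label{lemma:bulk}
If $\varepsilon$ is sufficiently small, depending only on $L$, then $V$ extends to a locally Lipschitz map $H\colon\R^3_+\to\R^3$ having stretch $m$ for a function $m(x,t)\ge\mu(x)$.
\end{lemma}

\begin{proof}
By \eqref{eq:V}, the map $A=V/|V|\colon\C\to\s^2$ has stretch $1/\sigma$. We use the following observation twice: if $u(x,t)$ is locally Lipschitz and $A'\colon\C\to\s^2$, then the map $(x,t)\mapsto e^{u}A'(x)$ has Jacobian $e^{3u}\,\partial_tu\,J_{A'}$.

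Let $u_0=\log(C_1\mu\sigma)$, where the bounded constant $C_1\ge1$ is chosen so that $1\le u_0-\log|V|\lesssim1$. Note that $|\nabla u_0|\le2\varepsilon/\sigma$. For $0\le t\le\sigma(x)$ we put
\[
H=e^uA,\qquad u=(1-t/\sigma)\log|V|+(t/\sigma)u_0.
\]
Here $e^u\simeq\mu\sigma$, $\partial_tu\simeq1/\sigma$, and $|\nabla u|\lesssim1/\sigma$. So $H$ has stretch $\mu$ in this region. It equals $V$ on the bottom and $e^{u_0}A$ on the top.

Define numbers $r_k$ by $r_0=0$ and
\[
r_{k+1}=r_k+\min_{|x|\le r_k+1}\sigma(x).
\]
Since $\sigma$ is bounded below on compact sets, $r_k\to\infty$. Put
\[
\sigma_k=2^{-k}\sigma\qquad\text{and}\qquad t_k(x)=3\sigma(x)-2\sigma_k(x)+\varepsilon\max\{r_k-|x|,0\}.
\]
Then $t_0=\sigma$, and $t_k\to\infty$ locally uniformly. By the choice of $r_k$,
\begin{equation}\label{eq:fronts}
\sigma_k\le t_{k+1}-t_k\le2\sigma\qquad\text{and}\qquad|\nabla t_k|\le4\varepsilon.
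\end{equation}
Let $s_k=(t_{k+1}-t_k)/\sigma_k\ge1$ and $u_{k+1}=u_k+s_k$. Since $|\nabla\log\sigma_k|\le\varepsilon/\sigma$, we obtain from \eqref{eq:fronts} that $|\nabla s_k|\le10\varepsilon/\sigma_k$. Summing a geometric series gives
\begin{equation}\label{eq:uk}
|\nabla u_k|\le10\varepsilon/\sigma_k\qquad\text{for all }k\in\N_0.
\end{equation}

For $t_k(x)\le t\le t_{k+1}(x)$, we define
\[
H=e^{u_k}\,P\circ\Phi,\qquad\text{where}\quad\Phi(x,t)=e^{s}\Lambda^k(A(x))\quad\text{and}\quad s=\frac{t-t_k(x)}{\sigma_k(x)}.
\]
By Lemma \ref{lemma:Lattes}, this map equals $e^{u_k}\Lambda^k\circ A$ for $t=t_k$. Since $s_k\ge1$, it equals $e^{u_{k+1}}\Lambda^{k+1}\circ A$ for $t=t_{k+1}$. So the pieces fit together. Each compact set meets only finitely many of them, and hence $H$ is locally Lipschitz on $\R^3_+$.

We have $\partial_ts=1/\sigma_k$ and, by \eqref{eq:fronts}, $|\nabla_xs|\le6\varepsilon/\sigma_k$. Also $\Lambda^k\circ A$ has stretch $1/\sigma_k$, uniformly in $k$. Therefore $\Phi$ and $P\circ\Phi$ have stretch $e^s/\sigma_k$. In the formula
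\[
DH=e^{u_k}\bigl(D(P\circ\Phi)+(P\circ\Phi)\otimes\nabla u_k\bigr),
\]
the last term in the parentheses has norm $\lesssim\varepsilon e^s/\sigma_k$ by \eqref{eq:uk}. Thus, for $\varepsilon$ small depending only on $L$, the map $H$ has stretch
\[
m=e^{u_k+s}/\sigma_k\ge e^{u_0}/\sigma\ge\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surface}]
Extend the map $F_1$ of Lemma \ref{lemma:layer} to $\R^3_+$ by
\[
F_1(x,t)=\Gamma(x)+RH(x,t-\sigma(x))\qquad\text{for }t\ge\sigma(x).
\]
The second term has stretch at least $R\mu$, while $\norm{D\Gamma}\lesssim\mu$. So we may fix $R$, depending only on $L$, for which $F_1$ has stretch $m'(x,t)\ge\mu(x)$ on all of $\R^3_+$, with constants depending only on $L$. Finally, put
\[
F(x,t)=F_1(x,t)+G(x)-\widetilde G(x).
\]
Then $F$ extends $G$. By Lemma \ref{lemma:triangulation}(3), the added term has derivative of norm $\lesssim\varepsilon\mu$. Since no constant depends on $\varepsilon$, the map $F$ has stretch $m'$ when $\varepsilon$ is small enough.
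\end{proof}

\section{Extension of planar quasiregular maps}

It remains to remove the critical points and poles. We first put them into a normal form adapted to the tilings. For a triangle $\Delta$ with center $z$, we write the points of the plane as $z+\rho(\xi-z)$, where $\xi\in\partial\Delta$ and $\rho\ge0$. In this section all constants are absolute.

\begin{lemma}\label{lemma:normal}
Let $g$ be a non-constant meromorphic function on $\C$. There are a quasiconformal homeomorphism $h$ of $\C$ of absolutely bounded distortion, and a locally finite family of disjoint closed triangles, for which $g_0=g\circ h$ has the following properties.
\begin{enumerate}
\item For each triangle $\Delta$ of the family there are integers $d,k\ge1$ such that $2^k\Delta$ is an upward lattice triangle of side $d$, and
\[
g_0(z+\rho(\xi-z))=M\bigl(\rho^d\cA(2^k\xi)\bigr)\qquad\text{for }\xi\in\partial\Delta,\ 0\le\rho\le1.
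\]
Here $M(\zeta)=a+\beta\zeta$ or $M(\zeta)=\beta/\zeta$, with $a\in\C$ and $\beta\in\C\setminus\{0\}$.
\item Outside the interiors of the triangles, $g_0$ is finite and, locally, a sense-preserving smooth immersion of bounded distortion on each tile of sufficiently high generation.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a locally finite family of disjoint discs centered at the critical points and poles of $g$. The map $h$ will be the identity outside these discs. Let $p$ be such a point, of local degree $d$. Near $p$ we have $g=g(p)+w^d$ or $g=w^{-d}$, where $w$ is a conformal coordinate vanishing at $p$.

We precompose $g$ with three homeomorphisms supported in the disc at $p$. The first is a diffeomorphism, $C^1$-close to the identity, after which $w=\beta_0(x-p)$ in a small disc $B(p,r)$. It is obtained by cutting off the map $x\mapsto w^{-1}(w'(p)(x-p))$ at a small radius.

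Next take $k$ with $2^{-k}d$ much smaller than $r$, and a triangle $\Delta$ as in (1) whose center $z$ satisfies $|z-p|\le2^{-k}$. The second homeomorphism is a diffeomorphism, supported in $B(p,r)$ and $C^1$-close to the identity, which is the translation by $p-z$ on $B(p,r/2)$. After it, $w=\beta_0(x-z)$ in a neighborhood of the set $\{\rho\le3\}$.

Let $\vartheta(\xi)$ be the angular parameter of constant speed on $\partial\Delta$ which agrees with $\arg(\xi-z)$ at the vertices, and let $r_\Delta$ be the inradius of $\Delta$. The third homeomorphism is given by
\[
\kappa(z+\rho(\xi-z))=z+\rho\,r_\Delta e^{i\vartheta(\xi)}\qquad\text{for }\rho\le1.
\]
Using smooth monotone cut-off functions of $\rho$, we deform $\vartheta(\xi)$ to $\arg(\xi-z)$ in the region $1\le\rho\le2$, and then $r_\Delta$ to $|\xi-z|\ge r_\Delta$ in the region $2\le\rho\le3$. Thus $\kappa$ is the identity for $\rho\ge3$. Up to similarity, $\kappa$ is one fixed bilipschitz map. Away from $z$, it is a smooth immersion on each of the three closed sectors bounded by the rays from $z$ through the vertices of $\Delta$. These rays lie on lines of the tiling $\cT_k$, so (2) holds.

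Finally, $\cA(2^k\xi)$ winds $d$ times around the equator at constant speed, and hence is a constant multiple of $e^{id\vartheta(\xi)}$. This gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Vaisala}]
We may assume that $f$ is non-constant. By Sto\"ilow factorization, $f$ is the composition of a $K$-quasiconformal homeomorphism of $\C$ and a meromorphic function $g$. So $f=g_0\circ h_0$, where $g_0$ is as in Lemma \ref{lemma:normal} and $h_0$ is quasiconformal, quantitatively. By the theorem of Ahlfors \cite{Ahlfors}, $h_0$ extends to a quasiconformal homeomorphism of $\R^3$, quantitatively. It therefore suffices to extend $g_0$ with an absolute bound for the distortion and without new poles.

Let $\Delta$ be one of the triangles, with $z$, $d$, $k$, and $M$ as in Lemma \ref{lemma:normal}. We denote also by $M$ the sense-preserving M\"obius extension of $M$ to $\R^3\cup\{\infty\}$. Define
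\[
\psi(z+\rho(\xi-z))=2^{-k}d\,(1-\rho)
\]
on $\Delta$, and put $\psi=0$ outside the triangles. Then $\psi$ is $2\sqrt3$-Lipschitz. The region between $\Delta$ and the graph of $\psi$ is a pyramid of fixed shape. Its points are
\[
y=(z,0)+\varrho\,(x-z,\psi(x)),\qquad x\in\Delta,\ 0\le\varrho\le1.
\]
On this pyramid we use the power map
\[
F(y)=M\bigl(\varrho^d\cA(2^kx)\bigr).
\]
The base of the pyramid corresponds to $x\in\partial\Delta$, so $F=g_0$ on the base. As functions of $y$, the coordinates satisfy $|\nabla\varrho|\lesssim2^k/d$ and $\norm{Dx}\lesssim1/\varrho$. The map $(x,\varrho)\mapsto y$ has Jacobian $2^{-k}d\varrho^2$, and $(x,\varrho)\mapsto\varrho^d\cA(2^kx)$ has Jacobian comparable to $4^kd\varrho^{3d-1}$. Hence $M^{-1}\circ F$ has stretch $2^k\varrho^{d-1}$, with constants independent of $d$. The only possible pole of $F$ in the pyramid is $(z,0)$, and it is then a pole of $g_0$.

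On the graph of $\psi$ we have thus prescribed the finite boundary values
\[
G(x)=\begin{cases}M(\cA(2^kx)),&x\in\Delta,\\(g_0(x),0),&x\text{ outside the triangles}.\end{cases}
\]
The map $G$ is $L$-admissible for an absolute constant $L$. Indeed, outside the triangles we take $\nu=e_3$. At a point $x\in\Delta$, the condition is invariant under sense-preserving conformal maps of the target, so we may verify it for $M^{-1}\circ G$. For $x$ in the interior of $\Delta$, we take $\nu=\cA(2^kx)$. For $x\in\partial\Delta$, the tiles inside $\Delta$ have positive normal $\cA(2^kx)$ at $x$, and the tiles outside have positive normal $e_3$. These two vectors are orthogonal, and we take $\nu=(\cA(2^kx)+e_3)/\sqrt2$.

Let $F_G$ be the extension of $G$ given by Proposition \ref{prop:surface}, and put
\[
F(x,t)=F_G(x,t-\psi(x))\qquad\text{for }t\ge\psi(x).
\]
Now $F$ is defined on $\R^3_+$, is locally Lipschitz in the spherical metric of the target, and satisfies \eqref{QR} with an absolute constant. It agrees with $g_0$ on $\C$ and has no other poles. Since $F$ maps $\C$ into $\C\cup\{\infty\}$, reflection in this plane extends $F$ to $\R^3$ with the same properties. This completes the proof.
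\end{proof}

\end{document}
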